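\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\begin{document}

\title{On complex multiplication in the Dwork pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dwork pencil is the deformation of the Fermat polynomial of degree $N$ in $N$ variables by the product of the variables. For $N\geq 5$, $N\neq 6,8,10$, we prove that the Fermat hypersurface is the only smooth member whose motive has complex multiplication. The same holds for the hypergeometric factor of the motive, and in particular for the mirror quintic. There is no restriction on the field of definition. The proof compares the zeros of the hypergeometric solutions with their Frobenius structure at a single small prime.
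\end{abstract}
\maketitle

\section{Introduction}

Let $N\geq 5$ and put $n=N-1$, $w=N-2$. Let $X_\lambda\subseteq{\mathbb P}^n$ be the hypersurface defined by
\[ f_\lambda=x_1^N+\cdots+x_N^N-N\lambda x_1\cdots x_N. \]
It is smooth when $\lambda^N\neq 1$. In the terminology of Adolphson and Sperber \cite{AS}, this is a monomial deformation of a Delsarte polynomial with $\ell_1=\cdots=\ell_N=1$. The group $\Gamma=\{\zeta\in\mu_N^N\mid\prod_j\zeta_j=1\}$ acts on $X_\lambda$. Let $V_\lambda$ be the $\Gamma$-invariant part of the primitive cohomology in degree $w$. It has rank $n$, its Hodge numbers all equal $1$, and it is the part of the cohomology that passes to the mirror family. Put $t=\lambda^{-N}$ and $\delta=t\frac{d}{dt}$. The Picard-Fuchs operator of $V_\lambda$ is
\begin{equation}\label{L}
L=\delta^n-tP(\delta),\qquad P(X)=\prod_{j=1}^n\Big(X+\frac jN\Big).
\end{equation}

At $\lambda=0$ the cohomology has complex multiplication and the zeta function is given by Hecke characters (Weil \cite{W}). This is what makes the origin the base point of Dwork's deformation method. We ask whether the pencil contains a second point of this kind.

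For $N\neq 6,8,10$, fix a prime $p$ such that
\begin{equation}\label{prime}
\begin{cases} p=2 & \text{if $N$ is odd,}\\ p=5 & \text{if $N=12$,}\\ (N+2)/4<p<(N-2)/2 & \text{if $N\geq 14$ is even.}\end{cases}
\end{equation}
In the last case $p$ exists by Bertrand's postulate. A Galois representation is \emph{potentially abelian} if some open subgroup has abelian image. Our main result is the following converse to Weil's theorem.

\begin{theorem}\label{main}
Let $N\geq 5$, $N\neq 6,8,10$, and let $a$ be an algebraic number with $a^N\neq 1$. If the $p$-adic realization of $V_a$ is potentially abelian, then $a=0$.
\end{theorem}

We say that a motive for absolute Hodge cycles \cite{De} has \emph{complex multiplication} if the identity component of its motivic Galois group is a torus.

\begin{corollary}\label{cm}
Let $N$ be as in Theorem~\ref{main} and let $a\in{\mathbb C}$, $a^N\neq 1$. The following are equivalent:\\
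{\bf (a)} $a=0$;\\
{\bf (b)} the motive $H^w(X_a)$ has complex multiplication;\\
{\bf (c)} the motive $V_a$ has complex multiplication.\\
If the Hodge classes on $X_a\times X_a$ are absolute Hodge, for instance algebraic, these conditions hold if and only if the Hodge structure $V_a$ has complex multiplication.
\end{corollary}

\begin{corollary}\label{delsarte}
Let $N$ be as in Theorem~\ref{main}. Let ${\bf a}_1,\dots,{\bf a}_N\in{\mathbb Z}^r$ be linearly independent with mean ${\bf a}_0\in{\mathbb Z}^r$, and let $Z_a\subseteq{\mathbb G}_m^r$ be defined by $\sum_jx^{{\bf a}_j}=Nax^{{\bf a}_0}$. If $a$ is algebraic and $a^N\neq 0,1$, then the $p$-adic cohomology $H^w(Z_a)$ is not potentially abelian.
\end{corollary}

Two things are left open. We do not treat $N=6,8,10$: the method needs a prime $p<N/2$ not dividing $N$, and for even $N$ our estimates need $p\geq 5$. We also do not remove the hypothesis on Hodge classes from the last assertion of Corollary~\ref{cm}.

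For $N=3,4$ the pencil has infinitely many members with complex multiplication. For $N\geq 5$ the Andr\'e-Oort conjecture for variations of Hodge structure (see Klingler \cite{Kl}) predicts finitely many, without saying which. Gukov and Vafa proposed that such points correspond to rational conformal field theories, and observed \cite[Section 7.5]{GV} that for $N=5$ the Fermat point is the only one known. Results such as those of Baldi, Binyamini, and Urbanik \cite{BBU} produce many algebraic points that are not special, but they do not account for all algebraic points. We know of no earlier determination of the points where $V_\lambda$ has complex multiplication for any $N\geq 5$.

The idea of showing by a congruence that canonical lifts leave a family is due to Dwork and Ogus \cite{DO}. Canonical lifts in Calabi-Yau families have been studied recently by Grabowski \cite{Gra} and Fu \cite{Fu}. The unit root solution and the coordinate $q$ of Section~4 go back to Dwork \cite{D1}, and the operator of Section~2 is a form of his Frobenius structure (see Kedlaya \cite{Ke} and Beukers and Vlasenko \cite{BV}). Proposition~\ref{unif} was suggested by the fact that the quasi-canonical lifts of Gross \cite{Gr} have uniformizers as parameters.

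We outline the proof. Complex multiplication at $a$ gives a basis of $p$-adic solutions of $L$ that vanish at $a$ to the orders $0,1,\dots,w$ and are permuted, up to scalars, by Frobenius (Section~3). If $a$ is a $p$-adic unit, this contradicts a congruence for Frobenius (Section~4). The main difficulty is the residue disc of the origin, where $a$ may be arbitrarily ramified. There a count of zeros forces $a$ to be a uniformizer, and this determines the Newton polygons of the solutions too precisely for the hypergeometric recurrence to hold (Section~5). The degrees $5$ and $7$ are borderline and are finished in Section~6.

{\bf Example.} For $N=3$ the member with $\lambda=-2$ has $j$-invariant $0$. So a uniformizer can be a point with complex multiplication, and the last step must use the value of $N$.

\section{The Frobenius structure}

Put $\kappa=\lfloor N/p\rfloor$. By \eqref{prime} we have $p\nmid N$ and $\kappa\geq 2$, and $p\nmid w$ unless $N=12$. If $N=2M$ is even, then
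\begin{equation}\label{even}
p\geq 5,\qquad p<M<2p-1,\qquad \kappa\leq 3,\qquad w/4-\kappa\geq 1/2.
\end{equation}
Let $W=W(\overline{\mathbb F}_p)$ and $K=W[1/p]$. Let $v$ be the valuation on $\overline K$ with $v(p)=1$, and let ${\mathcal O}$ be its valuation ring. Fix an extension $\sigma$ to $\overline K$ of the Frobenius of $K$. Congruences modulo $2p$ are thus modulo $4$ if $p=2$ and modulo $p$ otherwise.

We use the following standard facts \cite{BH,HST,Ka}. The family $V_\lambda$ descends to the complement of $t=0,1,\infty$ over ${\mathbb Z}[1/N]$. Its de Rham realization has the basis $\omega,\delta\omega,\dots,\delta^w\omega$, where $\omega$ is $\lambda$ times the usual holomorphic form and $L\omega=0$. The initial segments of this basis span the Hodge filtration. The monodromy group is Zariski dense in a symplectic or orthogonal group. The local monodromy at $t=0$ has infinite order. At $t=1$ it is a transvection for odd $N$ and a reflection for even $N$.

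For $0\leq d<p$ put
\[ r_d(X)=\prod_{i=0}^{d-1}\frac{P(X+i)}{(X+i+1)^n}\in{\mathbb Z}_p[[X]],\qquad R(t,X)=\sum_{d=0}^{p-1}t^dr_d(X). \]
The numerator of $r_d$ is the product of the $X+j/N$ with $0<j<dN$, $N\nmid j$. Exactly $\lfloor dN/p\rfloor$ of these $j$ are divisible by $p$. Hence, for some $\gamma\in{\mathbb Z}_p^\times$,
\begin{equation}\label{R}
R(t,X)\equiv 1+\gamma tX^\kappa\pmod{(p,X^{\kappa+1})},\qquad R(t,pX)\equiv 1\pmod{p^2}.
\end{equation}
Put also
\[ Q(X)=\frac{P(X+p-1)r_{p-1}(X)}{p^nP(X/p)}=\prod_{\substack{0<j<pN\\ p\nmid j,\ N\nmid j}}\Big(X+\frac jN\Big)\Big/\prod_{i=1}^{p-1}(X+i)^n. \]
Each nonzero residue modulo $p$ occurs $n$ times in the numerator, so $Q\equiv 1\pmod p$. For $p=2$, pairing $j$ with $2N-j$ gives
\begin{equation}\label{Q2}
Q(X)=\prod_{i=1}^{n/2}\big(1-(2i/N)^2(X+1)^{-2}\big).
\end{equation}

Call a series $H=\sum_jH_jX^j$ \emph{admissible} if all $j!H_j$ lie in ${\mathcal O}$ when $p$ is odd, and if all $H_j$ lie in ${\mathcal O}$ when $p=2$. The admissible series form a ring, which contains $e^{\beta X}$ for $\beta\in 2{\mathcal O}$.

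\begin{lemma}\label{G}
There is an admissible $G\in{\mathbb Q}_p[[X]]$ with $G(0)=1$, $G(pX)\equiv 1\pmod{2p}$, and $G(X+p)=Q(X)G(X)$.
\end{lemma}

\begin{proof}
Let $B_j$ be the Bernoulli numbers. The series
\[ g=\frac1p\int\log Q+\sum_{j\geq 1}\frac{B_jp^{j-1}}{j!}(\log Q)^{(j-1)}, \]
with the constant chosen so that $g(0)=0$, converges and satisfies $g(X+p)-g(X)=\log Q$. Take $G=\exp g$. Since $pB_j\in{\mathbb Z}_p$, we have $g'\in{\mathbb Z}_p[[X]]$. So all derivatives of $G$ at $0$ are integral, which suffices for odd $p$.

For $p=2$, Equation \eqref{Q2} shows that $\log Q$ and one of its primitives lie in $4{\mathbb Z}_2[[X]]$. Since $v(B_j2^{j-1}/j)\geq -1$, we get $g\in 2X{\mathbb Z}_2[[X]]$ and $G\in 1+2X{\mathbb Z}_2[[X]]$.
\end{proof}

Let $y$ be a function on a residue disc, expanded about the Teichm\"uller point. Applying $\sigma$ to the center and to the coefficients gives a function $y^\sigma$ on the conjugate disc. Put $y^\varphi(t)=y^\sigma(t^p)$; near $\lambda=0$ this means $y^\sigma(\lambda^p)$. Define
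\begin{equation}\label{F}
Fy=\sum_{d=0}^{p-1}t^dr_d(\delta)G(\delta)\,y^\varphi.
\end{equation}
This converges because $\delta^j(y^\varphi)=p^j(\delta^jy)^\varphi$. The sum $L\circ\sum_dt^dr_d(\delta)$ telescopes to $\delta^n-t^pQ(\delta)p^nP(\delta/p)$, so Lemma~\ref{G} gives
\begin{equation}\label{LF}
LFy=p^nG(\delta)(Ly)^\varphi.
\end{equation}
In particular $F$ carries solutions of $L$ to solutions.

The solutions at $\lambda=0$ (compare \cite[Equation (1.7)]{AS}) are the series
\begin{equation}\label{rec}
y=\sum_{k\geq 1,\ N\nmid k}c_k\lambda^k,\qquad\text{where $d_k:=(k-1)!\,c_k$ satisfies $d_{k+N}=k^Nd_k$.}
\end{equation}
Write $Fy=\sum_kc_k'\lambda^k$. Only the term $d=0$ of \eqref{F} contributes to exponents divisible by $p$, so
\begin{equation}\label{coef}
c'_{pk}=G(-pk/N)\,c_k^\sigma,\qquad G(-pk/N)\equiv 1\pmod p.
\end{equation}
For $1\leq k\leq n$ let $Y_k$ be the solution with $d_k=1$ and $d_i=0$ for the other $i\leq n$. Since $v((pk-1)!)=k-1+v((k-1)!)$, Equations \eqref{rec} and \eqref{coef} give
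\begin{equation}\label{fermat}
FY_k\in p^{k-1}{\mathbb Z}_p^\times\,Y_{pk},
\end{equation}
with indices taken modulo $N$. Thus $\det F$ has valuation $h:=nw/2$.

\begin{proposition}\label{crys}
Up to a factor in ${\mathbb Z}_p^\times$, the operator $F$ is the crystalline Frobenius of $V_\lambda$, where horizontal sections are identified with solutions by pairing with $\omega$.
\end{proposition}

\begin{proof}
The coordinates of $\delta^j\omega$ lie in $(1-t)^{-j}{\mathbb Z}_p[t]$, while the coefficients of the $(\delta^jy)^\varphi$ in \eqref{F} decrease geometrically. So \eqref{F} defines an overconvergent Frobenius structure on $L$. The crystalline one is also overconvergent \cite{Be}.

An irreducible Fuchsian equation with exponents in ${\mathbb Z}_{(p)}$, singular points distinct modulo $p$, and a full set of solutions on some residue disc has at most one such structure up to a scalar (\cite{D2}, \cite[Lemma 2.3.6]{Ke}). The scalar is a unit because both determinants have valuation $h$.
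\end{proof}

\section{Eigensolutions}

In Sections 3--6 we suppose that $a\neq 0$ satisfies the hypothesis of Theorem~\ref{main}, and we derive a contradiction. Fix an embedding of $\overline{\mathbb Q}$ in $\overline K$.

Let $E$ be the ${\mathbb Q}_p$-algebra generated by the image of an open subgroup that has abelian image. By Sen's theorem \cite{Sen}, $E\otimes{\mathbb C}_p$ contains the Hodge-Tate operator, which has $n$ distinct eigenvalues. So $E$ is commutative and semisimple of dimension $n$.

\begin{lemma}\label{good}
We have $v(a)\geq 0$. If $N$ is odd, then $v(1-a^N)=0$.
\end{lemma}

\begin{proof}
A semisimple abelian Hodge-Tate representation comes from algebraic Hecke characters \cite[Chapter III]{Se}, here all of weight $w$. By the Chebotarev theorem, the same characters give the semisimplified $\ell$-adic realization for a prime $\ell\neq p$. At our place above $p$ the Frobenius eigenvalues therefore all have the same weight, so inertia acts through a finite group.

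If $a$ reduced to the point $t=0$ or $t=1$, then by Abhyankar's lemma the image of inertia would contain a nonzero power of the local monodromy there. In the excluded cases that monodromy has infinite order.
\end{proof}

Let $S$ be the $K$-vector space of solutions of $L$ that are analytic on the residue disc of $a$. If $v(1-a^N)>0$, in which case $N$ is even, we mean analytic in $\sqrt{1-t}$.

\begin{proposition}\label{eigen}
The algebra $E$ acts on $S$, commuting with $F$, and $S\otimes\overline K$ is the sum of $n$ eigenlines with distinct characters. Call their generators, taken up to scalars, \emph{eigensolutions}.\\
{\bf (a)} The eigensolutions vanish at $a$ to the orders $0,1,\dots,w$.\\
{\bf (b)} They are permuted by $F$ and by ${\rm Gal}(\overline K/K)$. These permutations commute with the involution $y\mapsto y^*$ that exchanges the orders $i$ and $w-i$.\\
{\bf (c)} The Newton polygon of $F$ on $S$ lies on or above the polygon with slopes $0,1,\dots,w$.
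\end{proposition}

\begin{proof}
We claim that $S$, with the operator $F$ and the filtration by order of vanishing at $a$, is the filtered isocrystal attached to $V_a$. If $X_a$ has good reduction, this follows from Proposition~\ref{crys}, the crystalline comparison theorem \cite{Fa,Ts}, and the description of the Berthelot-Ogus isomorphism by parallel transport \cite{BO}.

In the remaining case the $p$-adic local system extends across $t=1$ after adjoining $\sqrt{1-t}$. By the purity theorem of Tsuji and Moon \cite{Mo}, a local system on the generic fiber of a smooth formal scheme is crystalline if it is so at the generic point of the special fiber. So the extension is crystalline. Its Frobenius agrees with \eqref{F} near the boundary of the disc, and therefore wherever \eqref{F} converges. This proves the claim.

Functoriality gives the action of $E$. It preserves the filtration, which gives (a). The algebra $E$ is stable under the adjoint for the cup product, so $y^*$ is the unique eigensolution not orthogonal to $y$. This gives (b). Part (c) is weak admissibility.
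\end{proof}

It follows that (a) holds at every conjugate of $a$ over $K$, and that the orders of $y$ and $y^*$ at such a point add up to $w$.

\section{Parameters of absolute value one}

Suppose that $v(a)=0$. Put $\tau=a^{-N}$, let $t_0\equiv\tau$ be the Teichm\"uller point, write $t=t_0(1+z)$, and put $\Lambda=W[[z]]$.

\begin{lemma}\label{coord}
There exist $y_0\in 1+p\Lambda$ and $q\in\Lambda$, with $q\equiv 1+z\pmod{(p,z^2)}$ and $q^\varphi\equiv q^p\pmod{2p}$, such that $y_0$ and $y_1=y_0\log q$ are solutions of $L$ with $Fy_j=p^jy_j$.
\end{lemma}

\begin{proof}
Write $Fy=\sum_ju_j(\delta^jy)^\varphi$, so that $\sum_ju_jX^j=R(t,pX)G(pX)$. By \eqref{R} and Lemma~\ref{G},
\[ \sum_ju_jX^j\equiv 1\pmod{2p},\qquad \delta u_j\equiv 0\pmod{p^2}. \]
Since $1-\varphi$ is surjective on $\Lambda/p\Lambda$, any additive operator on $\Lambda$ congruent to $\varphi$ modulo $p$ has a fixed point in $1+p\Lambda$. Let $y_0$ be such a fixed point of $F$.

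The operator $F_1=y_0^{-1}\circ F\circ y_0$ has the same form and satisfies the same congruences, now with $u_0=1$. Hence $\delta\circ F_1=pF_2\circ\delta$ with $F_2\equiv\varphi\pmod p$. Let $\eta\in 1+p\Lambda$ be fixed by $F_2$, and solve $\delta Z=\eta$. Then $F_1Z-pZ$ is constant, and after adding a constant to $Z$ it is zero. Thus $Z^\varphi-pZ\in 2p\Lambda$. In particular $Z$ has constant term in $2pW$, and $q=\exp Z$ lies in $\Lambda$ by the Dieudonn\'e-Dwork lemma. The congruences for $q$ follow.

Finally, \eqref{LF} gives $Ly_j=p^{n-j}G(\delta)(Ly_j)^\varphi$. For $j=0$, and then for $j=1$, the function $Ly_j$ lies in $\Lambda$, so it vanishes.
\end{proof}

By Proposition~\ref{eigen}(c) we have $S=Ky_0\oplus Ky_1\oplus S'$, where $S'$ is the part of slope at least $2$. So $y_0$ and $y_1$ are eigensolutions. Since $y_0(\tau)\neq 0$, we have $y_1(\tau)=0$, and $\zeta:=q(\tau)$ is a root of unity of $p$-power order. This zero is simple, so
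\begin{equation}\label{double}
\text{every element of $S'$ vanishes at $\tau$ to order at least $2$.}
\end{equation}
Let $\pi(y)$ be the coefficient of $y_0$ in $y\in S$. Then $y(\tau')=\pi(y)y_0(\tau')$ at every conjugate $\tau'$ of $\tau$. When $t_0=1$ this holds for either sign of $\sqrt{1-t}$, because changing the sign preserves $\pi$.

For an admissible series $H$ and a point $b$, define a linear form on solutions by
\[ [H]_b(y)=\sum_jp^jH_j\,(\delta^jy)(b). \]
We use it only when $v(1-b)\leq 1/(p-1)$ or $v(1-b)\geq 1$. In the second case we restrict it to the solutions holomorphic at $t=1$. The point $b=\tau^p$ is of one of these two kinds, since
\begin{equation}\label{qp}
q^\sigma(\tau^p)\equiv\zeta^p\pmod{2p}.
\end{equation}
If $b'=be^{p\beta}$ with $\beta\in 2{\mathcal O}$, then $[H]_{b'}=[He^{\beta X}]_b$ by Taylor's formula. From \eqref{F} we get
\begin{equation}\label{jets}
(\delta^iFy)(\tau)=\big[((X+\delta)^iR)(\tau,X)\,G\big]_{\tau^p}(y^\sigma),
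\end{equation}
and likewise at other points. Since $\pi(Fy)=\pi(y)^\sigma$, every conjugate $\tau'$ satisfies
\begin{equation}\label{line}
[R(\tau',X)G]_{\tau'^p}(y^\sigma)=y_0(\tau')\,\pi(y)^\sigma.
\end{equation}

Let ${\mathfrak a}=\{x\in{\mathcal O}\mid v(x)>1/(p-1)\}$ and ${\mathcal A}={\mathcal O}[X]/({\mathfrak a},X^{\kappa+1})$. Admissible series have images in ${\mathcal A}$, because $\kappa<p$ for odd $p$. The image of $G$ is a unit.

\begin{lemma}\label{indep}
If $[H]_b=0$, then $H=0$ in ${\mathcal A}$.
\end{lemma}

\begin{proof}
Let $i\leq\kappa$. Suppose first that $v(1-b)\leq 1/(p-1)$. Take the solution $y$ with $(\delta^iy)(b)=1$ and $(\delta^jy)(b)=0$ for the other $j<n$. The equation $Ly=0$ gives $v((\delta^jy)(b))\geq -j\,v(1-b)$. If $p=2$, then $v(1-b)=0$ by Lemma~\ref{good}, and $[H]_b(y)=0$ gives $v(H_i)\geq n-\kappa\geq 2$. If $p\geq 5$, then $v((\delta^jy)(b))\geq -j/2$, and \eqref{even} gives
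\begin{equation}\label{bound}
v(H_i)\geq\min_{j\geq w}\big(j-v(j!)-j/2\big)-\kappa\geq w/4-\kappa\geq 1/2>1/(p-1).
\end{equation}

If $v(1-b)\geq 1$, then $p\geq 5$. Multiplying $H$ by some $e^{\beta X}$, we may assume $b=1$. At $t=1$ the operator $\delta^{j-w}L$ has order $j$ in $\delta$, with integral coefficients and leading coefficient $-(2j-n+2)/2$. So there is a holomorphic solution with $(\delta^iy)(1)=1$ and $(\delta^jy)(1)=0$ for the other $j<w$. For $j\geq w$ it satisfies
\[ v((\delta^jy)(1))\geq -v\big(n(n+2)\cdots(2j-n+2)\big)\geq -v((2j)!)\geq -j/2. \]
Thus \eqref{bound} holds again.
\end{proof}

\begin{lemma}\label{two}
Let $\tau_1,\tau_2\in{\mathcal O}$ with $v(\tau_1-\tau_2)=1/(p-1)$. There are no $\alpha\in{\mathcal O}$ and $\beta\in 2{\mathcal O}$ with $R(\tau_1,X)e^{\beta X}=\alpha R(\tau_2,X)$ in ${\mathcal A}$.
\end{lemma}

\begin{proof}
By \eqref{R} we have $R(\tau_1,X)-R(\tau_2,X)=\gamma(\tau_1-\tau_2)X^\kappa\neq 0$ in ${\mathcal A}$. As $\kappa\geq 2$, the coefficients of $1$ and $X$ in the supposed identity give $\alpha-1\in{\mathfrak a}$ and $\beta\in{\mathfrak a}$. Then $e^{\beta X}=1$ in ${\mathcal A}$, a contradiction.
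\end{proof}

\begin{proposition}\label{unit}
The case $v(a)=0$ does not occur.
\end{proposition}

\begin{proof}
Suppose first that $\zeta$ has order greater than $2$. Choose a conjugate $\tau'$ of $\tau$ such that $q(\tau')/\zeta$ has order $p$. Then $v(\tau'-\tau)=1/(p-1)$, and by \eqref{qp} we have $\tau'^p=\tau^pe^{p\beta}$ with $\beta\in 2{\mathcal O}$. By \eqref{line} the forms $[R(\tau',X)e^{\beta X}G]_{\tau^p}$ and $[R(\tau,X)G]_{\tau^p}$ differ by a unit factor. This contradicts Lemmas \ref{indep} and~\ref{two}.

Suppose next that $\zeta=1$. Then $\tau\in W$ and $q^\sigma(\sigma\tau)=1$, so $\sigma\tau=\tau^pe^{p\beta}$ with $\beta\in 2{\mathcal O}$. By \eqref{double}, the forms $[e^{\beta X}]_{\tau^p}$ and $[Xe^{\beta X}]_{\tau^p}$ span the annihilator of $S'^\sigma$. The forms \eqref{jets} with $i=0,1$ lie in this annihilator, and the first one also kills $y_1^\sigma$. Lemma~\ref{indep} therefore gives, in ${\mathcal A}$ and at $t=\tau$,
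\[ RG=\alpha e^{\beta X},\qquad (XR+\delta R)G=(\alpha'+\alpha''X)e^{\beta X}. \]
Here evaluation on $y_0^\sigma$ and $y_1^\sigma$ shows that $\alpha$ is a unit and that $\alpha',\alpha''\in{\mathcal O}$. So $\delta R/R$ has degree at most $1$ in $X$. But by \eqref{R} it reduces to $\gamma\tau X^\kappa$ modulo the maximal ideal of ${\mathcal O}$, a contradiction.

There remains $p=2$, $\zeta=-1$. Again $\tau\in W$. Put $\tau_1=\sigma\tau$ and $\tau_2=\tau^2$. Then $q^\sigma(\tau_1)=-1$ and $q^\sigma(\tau_2)\equiv 1\pmod 4$. So $v(\tau_1-\tau_2)=1$ and $\tau_1^2=\tau_2^2e^{2\beta}$ with $\beta\in 2W$. By \eqref{line}, evaluation at $\tau_1$ is a unit multiple of $[R(\tau,X)G]_{\tau_2}$ on $S^\sigma$. Since $R(t,2X)G(2X)\equiv 1\pmod 4$, this reads
\[ y(\tau_1)=\alpha y(\tau_2)+4\sum_j\alpha_j(\delta^jy)(\tau_2)\qquad(y\in S^\sigma), \]
with $\alpha,\alpha_j\in W$ and $\alpha_j\to 0$. Replace $y$ by $Fy$, and apply \eqref{jets} and Lemma~\ref{indep} at $b=\tau_2^2$. We get $R(\tau_1,X)e^{\beta X}=\alpha R(\tau_2,X)$ in ${\mathcal A}$, contrary to Lemma~\ref{two}.
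\end{proof}

\section{Parameters near the origin}

From now on $\rho_0:=v(a)>0$, so $S$ is the space of series \eqref{rec}.

\begin{proposition}\label{small}
We have $\rho_0<p/(p-1)$.
\end{proposition}

\begin{proof}
Suppose not. For $k\geq 1$ put $\psi(k)=k\rho_0-(k-1)/(p-1)$. Then $\psi$ is increasing and subadditive, and $v(a^k/k!)\geq\psi(k)>k$. The matrices $A\in M_n({\mathcal O})$ with $v(A_{ij})\geq\psi(j-i)$ for all $j>i$ form a ring ${\mathcal R}$.

Let $J_{ik}$ be the value at $a$ of $(d/d\lambda)^{i-1}(Y_k/\lambda)$. It is the sum of the terms $d_la^{l-i}/(l-i)!$ over $l\geq i$, $l\equiv k\pmod N$, where $d_l\in{\mathbb Z}_p$ and $d_k=1$. So $J$ lies in ${\mathcal R}$ and is congruent to the identity. It is therefore a unit of ${\mathcal R}$. Also $v(J_{12})=\rho_0$.

Write the elements of $E$ as matrices in the basis $Y_k$, and let $A\in E\cap M_n(W)$. Since $A$ preserves the filtration, $A'=JAJ^{-1}$ is lower triangular, so $A\in{\mathcal R}$. Since $A$ commutes with $F$, Equation \eqref{fermat} gives
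\begin{equation}\label{orbit}
v(A_{pi,pj})=v(A_{ij})+i-j,\qquad A_{pi,pi}=A_{ii}^\sigma.
\end{equation}
If $A_{pi,pj}$ is a nonzero off-diagonal entry of least valuation, then $j>i$, and this valuation is at least $\psi(j-i)-(j-i)>0$. So $A$ is diagonal modulo $p$.

The reduction of $E\cap M_n(W)$ has dimension $n$ over ${\mathbb F}_p$. It therefore consists of all diagonal matrices with $A_{pi,pi}=A_{ii}^p$, and we may choose $A$ with $A_{11}\not\equiv A_{22}$. The $(1,2)$-entry of $JA=A'J$ then gives $v(A_{12})=\rho_0$. By \eqref{orbit} we get $v(A_{p,2p})=\rho_0-1$. Since $2p\leq n$, this contradicts $A\in{\mathcal R}$.
\end{proof}

For $y=\sum_kc_k\lambda^k$ and rational $\rho>0$, put $v_\rho(y)=\min_k(v(c_k)+k\rho)$. The exponents attaining the minimum are \emph{dominant at $\rho$}. Let $m_\rho(y)$ be the least of them and $m_\rho(y)+b_\rho(y)$ the greatest. Then $b_\rho(y)$ is the number of zeros of $y$ of valuation $\rho$.

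Choose $\xi$ with $v(\xi)=\rho$. The \emph{reduction of $y$ at $\rho$} is the polynomial in $\overline{\mathbb F}_p[u]$ obtained by scaling $y(\xi u)$ to be primitive and reducing. It is defined up to scaling the polynomial and the variable.

Suppose that $p\nmid k$, and let $j$ be the integer with $0<j<p$ and $p\mid k+jN$. By \eqref{rec}, every solution satisfies
\begin{equation}\label{drop}
v(c_k)=v(c_{k+jN})+v\big(k(k+1)\cdots(k+jN-1)\big).
\end{equation}
The last term is at least $v((jN)!)$. Put
\[ \epsilon(\rho)=\max_{0\leq j<p}\big(jN\rho-v((jN)!)\big),\qquad \rho^*=v(N!)/N. \]
For $p=2$ we have $v(N!)=\kappa+v(\kappa!)\geq(N+1)/2$, so $\rho^*>1/2$. For odd $p$ we have $\rho^*=\kappa/N>1/(2p)$. Equations \eqref{coef} and \eqref{drop} immediately give the following result.

\begin{lemma}\label{similar}
Let $y$ be a nonzero solution.\\
{\bf (a)} We have $v_{p\rho}(y)-\epsilon(\rho)\leq v_\rho(Fy)\leq v_{p\rho}(y)$.\\
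{\bf (b)} If $\rho<\rho^*$, then $\epsilon(\rho)=0$ and all dominant exponents of $y$ at $\rho$ are divisible by $p$.\\
{\bf (c)} If all dominant exponents of $Fy$ at $\rho$ are divisible by $p$, then its reduction at $\rho$ is the $p$-th power of the reduction of $y$ at $p\rho$.
\end{lemma}

Put $e=[K(a):K]$, so that $e\rho_0$ is a positive integer.

\begin{proposition}\label{unif}
We have $\rho_0=1/e$. If $\rho_0/p<\rho^*$, then every zero of an eigensolution with valuation in $(\rho_0/p,\rho_0]$ is a conjugate of $a$.
\end{proposition}

\begin{proof}
Let $\Phi(\rho)=\sum_yv_\rho(y)$, summed over a basis of eigensolutions. This function is concave and piecewise linear. Its slope drops at $\rho$ by $\sum_yb_\rho(y)$, and at $\rho_0$ this is at least $eh$ by Proposition~\ref{eigen}. The operator $F$ permutes the eigenlines and its determinant has valuation $h$. So Lemma~\ref{similar}(a) gives
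\[ h\leq\Phi(p\rho)-\Phi(\rho)\leq h+n\epsilon(\rho). \]
Let $D$ be the slope just to the right of $\rho_0$. The first inequality gives $(p-1)\rho_0D\geq h$. The second gives
\begin{equation}\label{jensen}
h+n\epsilon(\rho_0/p)\geq\Phi(\rho_0)-\Phi(\rho_0/p)\geq\Big(1-\frac1p\Big)\rho_0(D+eh)\geq\frac hp+\Big(1-\frac1p\Big)e\rho_0h.
\end{equation}
Hence
\begin{equation}\label{defect}
(e\rho_0-1)(1-1/p)\,w/2\leq\epsilon(\rho_0/p).
\end{equation}

Let $p$ be odd. Then $\rho_0/p<1/(p-1)$ by Proposition~\ref{small}. Since $jN<4p^2$, the sum of the $p$-adic digits of $jN$ is at most $2p+1$. So $\epsilon(\rho_0/p)\leq(2p+1)/(p-1)<3$. As $(1-1/p)w/2\geq 4$, we get $e\rho_0=1$.

Let $p=2$. If $\rho_0\leq 2\rho^*$, the right-hand side of \eqref{defect} vanishes and $e\rho_0=1$. Otherwise $1<\rho_0<2$, so $e\geq 2$, and \eqref{defect} gives $(2\rho_0-1)w/4\leq N\rho_0/2-(N+1)/2$. This says that $\rho_0\geq(N+4)/4>2$, which is false.

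Finally, if $\rho_0/p<\rho^*$, equality holds throughout \eqref{jensen}. The slope of $\Phi$ is then $D+eh$ on the whole interval $(\rho_0/p,\rho_0)$, which is the last assertion.
\end{proof}

For even $N=2M$ there is a unique eigensolution with $y=y^*$. We call it the \emph{middle} eigensolution. It vanishes to order $M-1$ at $a$. It is not isotropic, and $F$ multiplies the cup product by $p^w$ times a unit. So $F$ multiplies it by a constant of valuation $M-1$.

\begin{lemma}\label{ramified}
If $N$ is even, then $e\geq 2$.
\end{lemma}

\begin{proof}
Suppose that $\rho_0=1$, and let $y=\sum_kc_k\lambda^k$ be the middle eigensolution. By \eqref{rec} its dominant exponents at $1$ are at most $n$. For $1\leq k\leq n$ put $\nu_k=v(c_k)+k$, and let $k'\in[1,n]$ be the residue of $pk$ modulo $N$. Equation \eqref{fermat} gives
\begin{equation}\label{nu}
\nu_{k'}=\nu_k+\lfloor(k-1)/p\rfloor+\big(k'-\lfloor(k'-1)/p\rfloor-M\big).
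\end{equation}
By \eqref{even} the last bracket is negative for $k'\leq M$, zero for $k'=M+1$, and positive for $k'>M+1$. So a dominant exponent $k\leq p$ has $k'>M$. In particular $1$ is not dominant. As $b_1(y)\geq M-1$, the greatest dominant exponent is at least $M+1$.

Write that exponent as $k'$. Then \eqref{nu} forces $k'=M+1$, with $k\leq p$ and $k$ dominant. So the reduction of $y$ at $1$ is $u^2(u-c)^{M-1}$ with $c\neq 0$. By Lucas' theorem all of $2,\dots,k$ are dominant. Thus the residues of $2p,\dots,kp$ modulo $N$ all exceed $M$. Since $p<M$, this is possible only if $kp<N$. Then $kp=M+1<2p$, although $k\geq 2$.
\end{proof}

So $\rho_0/p<\rho^*$ in all cases. Write $e=p^se'$ with $p\nmid e'$.

\begin{lemma}\label{descent}
There is an integer $f=e/p^r$, with $0\leq r\leq s$, such that the following hold at $\rho=1/f$ for every eigensolution $y$.\\
{\bf (a)} The reduction of $y$ has at most $e'$ distinct nonzero roots, and $b_\rho(y)+b_\rho(y^*)=w/\rho$.\\
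{\bf (b)} The greatest dominant exponent of $Fy$ at $\rho$ is $p\,m_\rho(y)$, and this exponent is also dominant for $Fy$ at $\rho/p$.\\
Moreover, some eigensolution has a dominant exponent at $\rho$ that is prime to $p$.
\end{lemma}

\begin{proof}
By Proposition~\ref{unif}, $a$ is a uniformizer of $K(a)$. Its conjugates, divided by $a$, fall into $e'$ residue classes of $p^s$ elements each. So (a) holds at $\rho_0$. There are no zeros with valuation strictly between $\rho_0/p$ and $\rho_0$. Hence the greatest dominant exponent of $Fy$ at $\rho_0$ is its least dominant exponent at $\rho_0/p$. This equals $p\,m_{\rho_0}(y)$ by Lemma~\ref{similar}, so (b) holds at $\rho_0$.

Suppose that (a) and (b) hold at $\rho$, and that all dominant exponents at $\rho$ of all eigensolutions are divisible by $p$. By Lemma~\ref{similar}(c), the reductions at $p\rho$ are the $p$-th roots of those at $\rho$, and (a) and (b) hold at $p\rho$.

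It remains to show that this step can be taken at most $s$ times. Let $\mu(y)$ be the sum of the orders of $y$ at the $p^s$ conjugates in the class of $a$. It is the multiplicity of a root of the reduction at $\rho_0$, so it suffices to find $y$ with $p^{s+1}\nmid\mu(y)$. Since $\mu(y)+\mu(y^*)=wp^s$, we are done unless $N=12$.

For $N=12$, the number $\mu(y)/5^s$ is the mean of the orders at $a$ over the orbit of $y$ under wild inertia. If wild inertia acts trivially, take $y$ of order $1$. Otherwise it permutes the five pairs $\{y,y^*\}$ with $y\neq y^*$ cyclically, and some orbit has orders $5\pm 1,\dots,5\pm 5$ for some choice of signs. Their sum differs from $25$ by an odd number of absolute value at most $15$, so it is not divisible by $25$.
\end{proof}

\begin{proposition}\label{last}
We have $f=1$, and $N=5$ or $7$.
\end{proposition}

\begin{proof}
Choose an eigensolution $y$ such that $Fy=\sum_kc'_k\lambda^k$ has a dominant exponent at $\rho=1/f$ prime to $p$. Put $T=p\,m_\rho(y)$, and let $k=T-i$ be the greatest such exponent. The reversed reduction of $Fy$ has a nonzero logarithmic derivative that vanishes at infinity and has at most $e'$ poles, all simple. It vanishes at $0$ to order $i-1$, so $1\leq i\leq e'\leq f$.

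Write $k+jN=T+pl$ with $0<j<p$. We have $v(c'_k)=v(c'_T)+i/f$. Lemma~\ref{descent}(b) gives $v(c'_{k+jN})\geq v(c'_T)-l/f$. Thus \eqref{drop} gives
\begin{equation}\label{key}
\frac{i+l}f\geq v\big(k(k+1)\cdots(k+jN-1)\big)\geq\lfloor jN/p\rfloor\geq 2.
\end{equation}
The first inequality is an equality exactly when $k+jN$ is dominant for $Fy$ at $\rho/p$.

Since $i+l<f+\lfloor jN/p\rfloor+1$, this rules out $f\geq 3$. If $f\leq 2$, then $i<p$ and $l=\lfloor jN/p\rfloor$. So $f=2$ forces $i=l=2$, $p$ odd, and $N=2p+2$.

Let $p$ be odd. Applying Lemma~\ref{descent} to the middle eigensolution shows that $p-1$ divides $(M-1)f$. For $f=1$ this contradicts \eqref{even}. For $f=2$ it says that $p-1$ divides $2p$, which is false.

So $p=2$, $f=i=j=1$, and $l=\kappa=n/2$. Now \eqref{key} reads
\begin{equation}\label{key2}
1+\kappa\geq\kappa+v(\kappa!)+v\binom{k+n}n,
\end{equation}
and therefore $\kappa\leq 3$.
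\end{proof}

\section{Degrees five and seven}

Now $p=2$, $e=2^s$, and $\kappa=2$ or $3$. The reduction at $1$ of an eigensolution $y$ is $u^m(u+c)^b$ with $c\neq 0$. Call $(m,b)=(m(y),b(y))$ the \emph{type} of $y$. By Lemma~\ref{descent},
\[ b(y)+b(y^*)=w,\qquad m(Fy)+b(Fy)=2m(y). \]
Thus $m(y)+m(y^*)-w$ doubles when $y$ is replaced by $Fy$. Since $F$ permutes the eigensolutions, $m(y)+m(y^*)=w$. In particular $1\leq m\leq w-1$.

If $b(Fy)$ is odd, then $k=2m(y)-1$ is dominant for $Fy$ at $1$. So \eqref{key2} applies to $k$, and it must be an equality. Then $k+N=2(m(y)+\kappa)$ is dominant for $Fy$ at $1/2$. Hence
\begin{equation}\label{odd}
\text{if $b(Fy)$ is odd, then $\binom{2m(y)-1+n}n$ is odd and $b(y)\geq\kappa$.}
\end{equation}

\begin{lemma}\label{seven}
The case $N=7$ does not occur.
\end{lemma}

\begin{proof}
For $m(y)=1,2,3,4$ the binomial coefficient in \eqref{odd} is $7,84,462,1716$. So if $b(Fy)$ is odd, then $m(y)=1$, $b(y)\geq 3$, and $Fy$ has type $(1,1)$. Every pair $\{y,y^*\}$ contains a member with $b$ odd. The only types are therefore $(1,1)$ and $(4,4)$, and neither has $m=1$ and $b\geq 3$.
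\end{proof}

Let $N=5$. The possible dual pairs of types are $\{(1,1),(2,2)\}$ and $\{(1,3),(2,0)\}$. By \eqref{odd} and duality, the type of $Fy$ determines that of $y$, according to the cycle
\[ (2,2)\mapsto(1,3)\mapsto(1,1)\mapsto(2,0)\mapsto(2,2). \]
So each type occurs exactly once. Conjugation over $K$ preserves types, and hence fixes every eigenline.

Let $y$ have type $(2,2)$. Then $F^sy$ has $2^{s+1}$ zeros of valuation $2^{-s}$, distributed equally over the $2^s$ conjugates of $a$. So it has a double zero at $a$. The next lemma therefore completes the proof of Theorem~\ref{main}.

\begin{lemma}\label{five}
The function $F^sy$ does not have a multiple zero at $a$.
\end{lemma}

\begin{proof}
Suppose first that $s=0$. Write $x\sim x'$ if $v(x/x'-1)>0$, and put $c=a/2$. Normalize $y=\sum_kc_k\lambda^k$ by $c_2=1$, so that $Fy=\sum_kc'_k\lambda^k$ has $c'_4\sim 1$. The types of $y$ and $Fy$ give
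\[ c_4\sim\frac1{4c^2},\qquad c'_3\sim 2c,\qquad c'_2\sim 4c^2,\qquad c'_1\sim 8c^3. \]
By \eqref{rec} we have $c'_6=c'_1/120\sim c^3$ and $c'_8=27c'_3/280\sim c/4$. The relations $c'_{2k}\sim c_k^\sigma$ for $k=4,1,3$ now give $c^5\sim 1$, $c_1\sim 4c$, and $c_3\sim c^{-1}$.

So each of the first three terms of $\sum_kkc_ka^k$ is $\sim 8c^2$. The remaining terms have valuation greater than $3$. For even $k$ this holds because $v_1(y)=2$ and only $2$ and $4$ are dominant. For odd $k\geq 7$ it holds because all $v(d_i)\geq -1$, so that $d_k=(k-5)^5d_{k-5}$ has valuation at least $4$. Hence the sum has valuation $3$, and $y'(a)\neq 0$.

Now let $s\geq 1$, and let $\tilde y$ have type $(2,0)$. For a solution $\phi$, define the \emph{excess} at $\rho$ of a term of $\delta\phi$ to be its value under $v_\rho$ minus $v_\rho(\phi)$. Terms of even degree have excess at least $1$. By \eqref{drop}, a term of odd degree $k$ has excess at least $3-5\rho$, with equality only if $k+5$ is dominant.

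At $\rho=1/2$ the dominant exponents of $Fy$ are $4$ and $8$, and $v(3\cdot4\cdots7)=3$. So $\delta Fy$ has a single dominant term, of degree $3$ and excess $1/2$. It thus has no zero of valuation $1/2$, which settles $s=1$. The only dominant exponent of $F\tilde y$ is $4$, so all terms of $\delta F\tilde y$ have excess greater than $1/2$.

Pass to $F^2y$ and $F^2\tilde y$ at $\rho=1/4$. By \eqref{coef}, the excess in degree $2k$ is one more than the previous excess in degree $k$. In odd degrees the excess is at least $7/4$. So $\delta F^2y$ has a single dominant term, of excess $3/2$, while all terms of $\delta F^2\tilde y$ have greater excess. Put
\[ \Delta_i=F^i\tilde y\cdot\delta F^iy-F^iy\cdot\delta F^i\tilde y. \]
Since $F^2\tilde y$ has a single dominant term at $1/4$, so does $\Delta_2$.

We show by induction that $\Delta_i$ has a single dominant term at $2^{-i}$ for all $i\geq 2$. The functions $F^iy$ and $F^i\tilde y$ are killed by $(\delta-g_2)(\delta-g_1)$, where $g_1$ and $g_1+g_2$ are the logarithmic derivatives of $F^i\tilde y$ and $\Delta_i$. Logarithmic derivatives have $v_\rho\geq 0$, and $\delta$ does not decrease $v_\rho$. Hence, for all $j$, $k$, and $\rho$,
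\begin{equation}\label{minor}
v_\rho\big(\delta^jF^i\tilde y\cdot\delta^kF^iy-\delta^jF^iy\cdot\delta^kF^i\tilde y\big)\geq v_\rho(\Delta_i).
\end{equation}
Take $\rho=2^{-i-1}\leq 1/8$, so that $v_\rho(4t)>1$. By \eqref{R} and Lemma~\ref{G}, the differences $F\phi-\phi^\varphi$ and $\delta F\phi-2(\delta\phi)^\varphi$ are series in the $(\delta^j\phi)^\varphi$ whose coefficients are independent of $\phi$ and have $v_\rho\geq v_\rho(4t)$. With \eqref{minor} this gives
\[ v_\rho(\Delta_{i+1}-2\Delta_i^\varphi)>v_\rho(2\Delta_i^\varphi), \]
which completes the induction. So $\Delta_s(a)\neq 0$ for $s\geq 2$, and the lemma follows.
\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cm}]
The nonzero eigenspaces of $\mu_N^N$ in the primitive cohomology of $X_0$ are lines, so (a) implies (b). Clearly (b) implies (c).

Assume (c). An open subgroup of the absolute Galois group of ${\mathbb Q}(a)$ acts on the $p$-adic realization through the motivic Galois group \cite[Section 2]{De}, so this realization is potentially abelian. If $a$ were transcendental, the image would contain the monodromy group, which has no abelian subgroup of finite index. So $a$ is algebraic, and $a=0$ by Theorem~\ref{main}.

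Finally, (c) implies that the Hodge structure $V_a$ has complex multiplication. Conversely, if it does, its endomorphism algebra is commutative and semisimple of dimension $n$, since the Hodge numbers equal $1$. If these endomorphisms are absolute Hodge, the motivic Galois group commutes with them and lies in a torus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{delsarte}]
Let $U_a$ be the hypersurface $\sum_ju_j=Na$ in the torus $\prod_ju_j=1$. It is the quotient by $\Gamma$ of the open subset $x_1\cdots x_N\neq 0$ of $X_a$. The complement of that subset does not depend on $a$, and the local system $V_\lambda$ is irreducible and nonconstant. So $V_a$ embeds in $H^w(U_a)$.

The variety $Z_a$ is the inverse image of $U_a$ under the surjective homomorphism of tori $u_j=x^{{\bf a}_j-{\bf a}_0}$. It is thus the product of a torus and a finite \'etale cover of $U_a$. Hence $V_a$ embeds in $H^w(Z_a)$, and Theorem~\ref{main} applies.
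\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Adolphson and S. Sperber, \emph{On monomial deformations of generalized Delsarte polynomials}, arXiv preprint, December 2023.

\bibitem{BBU} G. Baldi, G. Binyamini, and D. Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.

\bibitem{Be} P. Berthelot, \emph{G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$}, M\'em. Soc. Math. France {\bf 23} (1986).

\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. {\bf 72} (1983).

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. {\bf 95} (1989).

\bibitem{BV} F. Beukers and M. Vlasenko, \emph{Dwork crystals III: from excellent Frobenius lifts towards supercongruences}, Int. Math. Res. Not. (2023).

\bibitem{De} P. Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. {\bf 900}, Springer, 1982.

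\bibitem{D1} B. Dwork, \emph{$p$-adic cycles}, Publ. Math. IH\'ES {\bf 37} (1969).

\bibitem{D2} B. Dwork, \emph{On the uniqueness of Frobenius operator on differential equations}, Adv. Stud. Pure Math. {\bf 17} (1989).

\bibitem{DO} B. Dwork and A. Ogus, \emph{Canonical liftings of Jacobians}, Compositio Math. {\bf 58} (1986).

\bibitem{Fa} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Fu} Y. Fu, \emph{$p$-adic rigidity, supercongruences, and canonical lifts in Calabi-Yau families}, arXiv:2609.36045.

\bibitem{Gra} P. Grabowski, \emph{Canonical liftings of Calabi-Yau hypersurfaces: Dwork hypersurfaces}, arXiv:2401.07945.

\bibitem{Gr} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. {\bf 84} (1986).

\bibitem{GV} S. Gukov and C. Vafa, \emph{Rational conformal field theories and complex multiplication}, Comm. Math. Phys. {\bf 246} (2004).

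\bibitem{HST} M. Harris, N. Shepherd-Barron, and R. Taylor, \emph{A family of Calabi-Yau varieties and potential automorphy}, Ann. of Math. {\bf 171} (2010).

\bibitem{Ka} N. Katz, \emph{Another look at the Dwork family}, Progr. Math. {\bf 270}, Birkh\"auser, 2009.

\bibitem{Ke} K. Kedlaya, \emph{Frobenius structures on hypergeometric equations}, arXiv:1912.13073.

\bibitem{Kl} B. Klingler, \emph{Hodge loci and atypical intersections: conjectures}, arXiv:1711.09387.

\bibitem{Mo} Y. S. Moon, \emph{A note on purity of crystalline local systems}, Doc. Math. {\bf 29} (2024).

\bibitem{Sen} S. Sen, \emph{Lie algebras of Galois groups arising from Hodge-Tate modules}, Ann. of Math. {\bf 97} (1973).

\bibitem{Se} J.-P. Serre, \emph{Abelian $\ell$-adic Representations and Elliptic Curves}, Benjamin, 1968.

\bibitem{Ts} T. Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. {\bf 137} (1999).

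\bibitem{W} A. Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. {\bf 73} (1952).

\end{thebibliography}

\end{document}
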